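# Lagrangian foliations which cannot be extended

Claude

*Autonomous unpublished manuscript*

**Abstract.** For each $n\ge 2$, a Lagrangian foliation is constructed near an $n$–disk in $\mathbb R^{2n}$ which is not part of any Lagrangian foliation of any closed symplectic $2n$–manifold. Thus Thurston's relative h–principle has no Lagrangian version. The obstruction is a continuation principle for disks in leaves. This principle also shows that Lagrangian foliations of closed symplectic 4–manifolds have no vanishing cycles, and that a symplectic manifold with a Lagrangian foliation, both standard at infinity, is standard.

## 0 Introduction

Let $(X,\omega)$ be a symplectic manifold of dimension $2n\ge 4$. A Lagrangian foliation of $X$, or real polarization, is a smooth nonsingular foliation by $n$–dimensional leaves on which $\omega$ vanishes. Its codimension is at least two, and ordinary foliations are flexible in that range. Thurston [10] proved that a plane field of codimension at least two, whose normal bundle carries a Haefliger structure, is homotopic to a foliation. His theorem holds relative to any closed set near which these data already come from a foliation. Here we show that the Lagrangian version of this relative theorem is false. It fails on every closed $X$ which has a Lagrangian plane field at all, and the closed set can be a disk.

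Give $\mathbb R^{2n}$ coordinates $(y,\eta)\in\mathbb R^n\times\mathbb R^n$ and the form $\omega_0=\sum d\eta_i\wedge dy_i$. Let $e_1,\dots,e_n$ be the standard basis of $\mathbb R^n$. By the "cup" we mean the piecewise smooth $n$–disk
$$A=\{(y,0): |y|\le 1\}\ \cup\ \{(y,te_1): |y|=1,\ 0\le t\le 1\}.$$

**Theorem 1.** *For each $n\ge2$ there exist a neighborhood $N$ of $A$ and a Lagrangian foliation $\mathcal G$ of $N$ with the following properties:*

1. *Along $A$, the foliation $\mathcal G$ is tangent to the planes $\{\eta=\text{const}\}$.*
2. *Let $\mathcal F$ be any Lagrangian foliation of any closed symplectic $2n$–manifold $(X,\omega)$. Then no embedding of a neighborhood of $A$ into $X$ pulls $\omega$ back to a positive constant multiple of $\omega_0$ and $\mathcal F$ back to $\mathcal G$.*
3. *Every Lagrangian plane field $\tau$ on a closed symplectic $2n$–manifold $X$ is homotopic, through Lagrangian plane fields, to a field $\tau'$ which is tangent to a rescaled copy of $\mathcal G$ near a copy of $A$. No Lagrangian foliation of $X$ is tangent to $\tau'$ near this disk.*

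**Remark 2.** Since $A$ has contractible neighborhoods, neither bundle theory nor Haefliger's classifying space can detect this obstruction. Nor can the obstruction be removed by changing the topology of $X$, or its symplectic form, away from $A$.

Weinstein [12] showed that the leaves of a Lagrangian foliation are affine manifolds, and all of our arguments rest on this fact. For the resulting theory of germs along compact leaves, due to Currás-Bosch and Molino, see Tsemo [11]. Gotay [3] gave examples of symplectic manifolds without polarizations, and Hamilton and Kotschick [5] give an account of the global theory. The obstructions to existence that we know of from earlier work are topological. Rigidity for foliations with *symplectic* leaves has been found by Gironella, Niederkrüger and Toussaint [2]; their Lagrangian vanishing cycles are different from the objects studied here.

A *vanishing cycle* is a loop which is essential in its leaf but is the end of a family of loops, each of the others null-homotopic in its own leaf. Vanishing cycles drive Novikov's theorem [8] on codimension one foliations of 3–manifolds. In higher codimension they can occur freely, and there is no compact leaf theorem [7]. For Lagrangian surfaces they do not occur at all.

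**Theorem 3.** *Let $\mathcal F$ be a Lagrangian foliation of a closed symplectic 4–manifold. If a loop in a leaf is a uniform limit of loops, each lying in a leaf and null-homotopic there, then it is null-homotopic in its own leaf. In particular $\mathcal F$ has no vanishing cycles.*

Next let $\mathcal F_0$ be the foliation of $(\mathbb R^{2n},\sum dx_i\wedge dp_i)$ by the planes $\{x=\text{const}\}$. We say that $(X,\omega,\mathcal F)$ is "standard at infinity" if $X$ is connected and the complement of a compact subset of $X$ is identified with the complement of a compact subset of this model. The identification must respect the forms and the foliations, and must match up the sequences which leave every compact set.

**Theorem 4.** *If $(X,\omega,\mathcal F)$ is standard at infinity and $n\ge2$, then there is a unique symplectomorphism $\mathbb R^{2n}\to X$ which takes $\mathcal F_0$ to $\mathcal F$ and equals the given identification outside a compact set.*

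Thus the Lagrangian foliations of $\mathbb R^{2n}$ which equal $\mathcal F_0$ outside a compact set correspond bijectively to the compactly supported symplectomorphisms. In dimension four, it follows that the h–principle fails even when the prescribed part of the foliation is linear.

**Corollary 5.** *The Lagrangian plane fields on $\mathbb R^4$ which are tangent to $\mathcal F_0$ outside a compact set fall into two classes under compactly supported homotopy. Exactly one of them contains a Lagrangian foliation.*

*Proof.* The Lagrangian Grassmannian $U(2)/O(2)$ is doubly covered by $S^1\times S^2$, so the classes form $\pi_4(S^2)=\mathbb Z/2$. By Theorem 4, a foliation in either class is $\Phi(\mathcal F_0)$ for a compactly supported symplectomorphism $\Phi$. The group of these is contractible, by a theorem of Gromov [4] (see also [6, Section 9.5]). Hence the class is trivial. ∎

**Example 6.** Some completeness is needed in Theorem 3. If we delete a point from $(\mathbb R^4,\mathcal F_0)$, a circle around the puncture in its leaf is a vanishing cycle.

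**Remark 7.** We settle the relative existence problem, not the absolute one. We do not know whether every Lagrangian plane field on a closed symplectic manifold is homotopic to a Lagrangian foliation when no part of the foliation is prescribed. In particular we do not decide whether a $K3$ surface has a Lagrangian foliation (see [5]).

## 1 The proofs, with details deferred

From now on $\mathcal F$ is a Lagrangian foliation of $(X,\omega)$, and $X$ is either closed or standard at infinity. We fix a metric $g=\omega(\cdot,J\cdot)$, where $J$ is a compatible almost complex structure. In the second case we take $g$ to be Euclidean outside a compact set. In both cases $g$ is complete.

A *sweep* of a manifold $W$ over an interval $I$ is a smooth map $f\colon W\times I\to X$ such that each $f_t=f(\cdot,t)$ is tangent to $\mathcal F$ and $\partial_tf$ is orthogonal to $\mathcal F$. The *track* of $w\in W$ is the path $t\mapsto f(w,t)$.

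Call a compact connected subset $K$ of a manifold $U$ *solid* if:

- each point of $K$ has arbitrarily small connected neighborhoods in $K$, and
- $K$ has arbitrarily small open neighborhoods in $U$ which are connected and simply connected.

A closed ball is solid. We write $\partial K$ for the frontier of $K$ in $U$.

The continuation principle is the following statement, which is proved in Section 4.

**Proposition 8.** *Let $f_0$ be an immersion of an $n$–manifold $U$ into a leaf, and let $K\subset U$ be solid. Let $S$ be a closed connected manifold and $\sigma\colon S\to U$ a smooth map with $\partial K\subset\sigma(S)\subset K$. Suppose $\gamma$ is a sweep of $S$ over $[0,1]$ with $\gamma_0=f_0\circ\sigma$. Then $f_0$ extends to a sweep $f$ over $[0,1]$ of some neighborhood of $K$, such that each $f_t$ is an immersion and $f_t\circ\sigma=\gamma_t$.*

In other words, a disk in a leaf can follow its boundary wherever the boundary is swept. This is modelled on the Kontinuitätssatz of several complex variables, with affine functions in place of holomorphic ones.

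We will also use *developing maps* (Section 2). A connected, simply connected $n$–manifold immersed in a leaf has an affine immersion into $\mathbb R^n$, and any affine coordinates on a connected open subset extend to such an immersion.

*Proof of Theorem 1.* Let $D\subset\mathbb R^n$ be the closed unit ball. In Section 3 (Lemma 11) we construct $N$ and $\mathcal G$ so that:

- (a) Every tangent plane of $\mathcal G$ is a graph over the $y$–plane.
- (b) Near each point $(y,te_1)$ of $A$, the plaque through that point lies in $\{\eta=te_1\}$.
- (c) There is a smooth map $P\colon\mathbb R^n\to\mathbb R^n$ which, for $y$ near $\partial D$, gives affine coordinates $(y,e_1)\mapsto P(y)$ on the leaf through the rim of the cup. It satisfies $\det dP=1$ near $\partial D$ and $\int_D\det dP<0$.

Property (b) gives (1).

For (2), suppose that there is such an embedding. Rescale $\omega$ so that it is symplectic, identify a neighborhood of $A$ with its image, and choose $J$ so that $g$ is Euclidean near $A$. By (b), the formula $(y,t)\mapsto(y,te_1)$ defines a sweep over $[0,1]$ of a thin shell around $\partial D$. Since $n\geq 2$, the sphere $\partial D$ is connected, so Proposition 8 applies with $K=D$, $S=\partial D$ and $f_0(y)=(y,0)$. We get an immersion $f_1$ of a neighborhood of $D$ into a leaf of $\mathcal F$. By uniqueness of sweeps (Lemma 12), $f_1(y)=(y,e_1)$ for $y$ near $\partial D$.

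Let $Q$ be the developing map for $f_1$ which equals $P$ near $\partial D$. As $Q$ is an immersion and $\det dQ=1$ near $\partial D$, we have $\det dQ>0$ on all of $D$. Stokes' theorem now gives the contradiction
$$0<\int_D\det dQ=\int_{\partial D}P_1\,dP_2\wedge\dots\wedge dP_n=\int_D\det dP<0 .$$

For (3), place a rescaled copy of a neighborhood of $A$ in a Darboux ball. The Lagrangian Grassmannian is connected, so we can homotope $\tau$ to be tangent to the planes $\{\eta=\text{const}\}$ on this ball. By (a), $T\mathcal G$ is the field of graphs of a function $M$ whose values are symmetric matrices. Choose a cutoff function $\beta$ which equals $1$ near $A$ and is supported where $M$ is defined. The graphs of $s\beta M$, for $0\le s\le1$, give the homotopy to $\tau'$. The last assertion follows from (2). ∎

*Proof of Theorem 3.* Cover the given loop by a chain of foliation charts and let $T$ be a small round transversal disk, centered at its base point $0$. Following the chain gives a smooth family of paths $\Gamma_x$, for $x\in T$. Each $\Gamma_x$ lies in a leaf and runs from $x$ to $h(x)$, where $h$ is the holonomy, and $\Gamma_0$ is homotopic in its leaf to the given loop. Let
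$$O=\{x\in T : h(x)=x \text{ and } \Gamma_x \text{ is null-homotopic in its leaf}\}.$$
The set $O$ is open, because a null-homotopy lifts to nearby leaves (Reeb stability, see [1]). Any leafwise loop close enough to the given one follows the same chain of charts, so it is homotopic in its leaf to some closed $\Gamma_x$. Hence $O\ne\emptyset$.

Suppose that $0\notin O$. Travel along the straight segment from a point of $O$ to $0$, and let $x_*$ be the first point which is not in $O$. Then $h$ fixes the segment pointwise up to and including $x_*$. By Lemma 12(4), we can sweep the loop $\Gamma_{x_*}$ a short way backwards over the segment. For short times the swept loops are homotopic in their leaves to the corresponding loops $\Gamma_x$. Reversing and rescaling time, we get a sweep $\gamma$ of $S^1$ over $[0,1]$ such that $\gamma_0$ is null-homotopic in its leaf and $\gamma_1=\Gamma_{x_*}$.

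Let $f_0\colon U\to X$ be the universal covering of the leaf containing $\gamma_0$. The developing map immerses $U$ in $\mathbb R^2$, so $U$ is not a sphere and is therefore a plane. Lift $\gamma_0$ to a loop $\sigma$ in $U$, and let $K$ be the complement of the unbounded component of $U-\sigma(S^1)$. In Section 5 (Lemma 13) we check that $K$ is solid and that $\partial K\subset\sigma(S^1)\subset K$.

By Proposition 8, $\gamma_1=f_1\circ\sigma$, where $f_1$ maps a neighborhood of $K$ into a leaf. We may take this neighborhood to be simply connected. So $\gamma_1$ is null-homotopic in its leaf, contradicting $x_*\notin O$. ∎

*Proof of Theorem 4.* Choose $R$ so that $\omega$, $\mathcal F$ and $g$ are standard wherever $|x|>R$ or $|p|>R$. Let $D=\{|p|\le2R\}$ and fix $x_0$ with $|x_0|>R$. Given $x\in\mathbb R^n$, apply Proposition 8 to $K=D$, the immersion $f_0(p)=(x_0,p)$, and the sweep
$$\gamma(p,t)=(x_0+t(x-x_0),\,p),\qquad p\in\partial D .$$
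The resulting immersion $f_1$ equals $p\mapsto(x,p)$ near $\partial D$, by Lemma 12. So $f_1|D$ extends by this formula to an immersion $F$ of $\mathbb R^n$ into a leaf.

Let $Q\colon\mathbb R^n\to\mathbb R^n$ be the developing map for $F$ which is the identity on the connected set $\mathbb R^n-D$. It is a proper local diffeomorphism, hence a diffeomorphism. Thus $\Phi_x=F\circ Q^{-1}$ is an affine immersion of $\mathbb R^n$ into a leaf, and $\Phi_x(p)=(x,p)$ for $|p|\ge 2R$.

Put $\Phi(x,p)=\Phi_x(p)$, and fix $p_0$ with $|p_0|=3R$. Since $\Phi_x$ is affine,
$$\Phi(x,p)=\exp_{(x,p_0)}(p-p_0),$$
where $\exp$ is the exponential map of the affine connection on the leaves. This formula shows that $\Phi$ is smooth, and that $\Phi(x,p)=(x,p)$ when $|x|>R$. So $\Phi$ is the given identification outside a compact set.

Let $\Omega=\Phi^*\omega$. It vanishes on the planes $\{x=\text{const}\}$. By Lemma 9 below, $\Omega(\partial_{x_i},\partial_{p_j})$ is independent of $p$, so it equals $\delta_{ij}$. Therefore
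$$\Omega=\sum dx_i\wedge dp_i+\sum_{i<j}a_{ij}\,dx_i\wedge dx_j .$$
Because $d\Omega=0$, the functions $a_{ij}$ are independent of $p$. They vanish for large $p$, so they vanish everywhere and $\Phi$ is symplectic.

In particular $\Phi$ is a proper local diffeomorphism, and so a covering of $X$. Points far out in $X$ have one preimage, so $\Phi$ is a diffeomorphism. Finally, any symplectomorphism as in the statement is affine on each leaf, so it is given by the same exponential formula. This proves uniqueness. ∎

## 2 Affine background

We recall Weinstein's construction [12]. Let $x=(x_1,\dots,x_n)$ be a local submersion whose fibers are the plaques of $\mathcal F$. The Hamiltonian vector fields $V_i$ of the functions $x_i$ span $T\mathcal F$, and they commute because the $x_i$ Poisson commute. A different choice of $x$ changes this frame by a matrix which is constant on plaques. Declaring the $V_i$ parallel therefore defines a flat, torsion free connection $\nabla$ on each leaf. If locally $\omega=\sum dx_i\wedge dP_i$, then $V_i=\pm\partial/\partial P_i$, so the $P_i$ are affine coordinates on the plaques.

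Parallel 1–forms are closed, since $\nabla$ is torsion free. On a connected, simply connected $n$–manifold immersed in a leaf, a parallel coframe on a connected open set extends globally, and its primitives give the developing map.

**Lemma 9.** *Let $f_t\colon U\to X$ be a smooth family of immersions of an $n$–manifold into leaves. Then the 1–form $\theta_t=\omega(\partial_tf,\,df_t(\cdot))$ on $U$ is parallel for $f_t^*\nabla$. If $f$ is a sweep, then $|\theta_t|=|\partial_tf|$, where $\theta_t$ is measured with the metric $f_t^*g$.*

*Proof.* Locally $x\circ f_t$ is a function $\xi(t)$ of $t$ alone. Thus $\omega(\partial_tf,V_i)=\pm\,\xi_i'(t)$ is locally constant on $U$, which is the first claim. For the second, $\omega(v,w)=g(Jv,w)$, and $J$ maps $(T\mathcal F)^\perp$ isometrically onto $T\mathcal F$. ∎

The difference between $\nabla$ and the Levi-Civita connection $\nabla^g$ of the leaves is a smooth tensor on $X$. Under our standing assumptions it has compact support. Hence there is a constant $\Lambda$ such that every $\nabla$–parallel 1–form $\theta$ on an open subset of a leaf satisfies $|\nabla^g\theta|\le\Lambda|\theta|$. It follows that
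$$|\theta|\ \text{changes by a factor of at most } e^{\Lambda}\ \text{along any leafwise path of length at most } 1. \tag{2.1}$$

The next lemma plays the part of the maximum principle and the Cauchy estimate. What matters is that its constant does not depend on the size of $K$.

**Lemma 10.** *Let $U$ be a connected $n$–manifold immersed in a leaf, with the induced metric and connection. Let $K\subset U$ be compact, and let $u\colon U\to\mathbb R$ be a nonconstant function with $du$ parallel. Then*
$$\max_K|du|\ \le\ e^{\Lambda}\max\Big\{\max_{\partial K}|du|,\ \ \max_{\partial K}u-\min_{\partial K}u\Big\}.$$

*Proof.* Since $du$ is parallel and not identically zero, it vanishes nowhere. So $u|K$ takes its maximum and minimum on $\partial K$.

Given $k\in K$, follow the gradient line of $u$ from $k$ at unit speed. If it meets $\partial K$ within length $1$, then $|du(k)|\le e^\Lambda\max_{\partial K}|du|$ by (2.1). Otherwise it stays in the compact set $K$ for length $1$. By (2.1), $u$ then increases along it by at least $e^{-\Lambda}|du(k)|$. This increase is at most $\max_{\partial K}u-\min_{\partial K}u$. ∎

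## 3 Constructing $(N,\mathcal G)$

As we move up the side of the cup, we push the upper hemisphere of $\partial D$ down through the lower one. This happens only in the affine coordinates of the leaves; in $\mathbb R^{2n}$ the sphere is simply translated.

**Lemma 11.** *There is a Lagrangian foliation $\mathcal G$ of a neighborhood $N$ of $A$ with properties (a), (b) and (c) of Section 1.*

*Proof.* Write $y=(y',y_n)$ and choose smooth functions as follows:

- $b(y')\ge0$ is supported in $\{|y'|<1/2\}$ and has $\int b>\operatorname{vol}(D)$;
- $\rho(y_n)$ equals $0$ for $y_n\le-1/2$ and $1$ for $y_n\ge1/2$;
- $\chi(t)$ equals $0$ for $t\le1/4$, and $\chi(1)=1$.

Put $\psi(y)=-b(y')\rho(y_n)$. The support of $\partial\psi/\partial y_n$ lies in $\{|y'|\le 1/2,\ |y_n|\le1/2\}$, which is in the interior of $D$. Thus
$$\frac{\partial\psi}{\partial y_n}=0\ \text{ near }\partial D,\qquad \int_D\frac{\partial\psi}{\partial y_n}=-\int b. \tag{3.1}$$

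Consider the generating function
$$H(x,y)=x\cdot y+\chi(x_1)\,x_n\,\psi(y)$$
and the map
$$\Psi(x,y)=(y,\partial_yH)=\big(y,\ x+\chi(x_1)\,x_n\operatorname{grad}\psi(y)\big).$$
Let $\hat A=(\{0\}\times D)\cup([0,1]e_1\times\partial D)$. Because $n\ge2$, we have $x_n=0$ whenever $x=te_1$. So $\Psi(te_1,y)=(y,te_1)$ for all $y$, and $\Psi$ maps $\hat A$ bijectively onto $A$. Along $\hat A$,
$$\det\frac{\partial\eta}{\partial x}=1+\chi(x_1)\frac{\partial\psi}{\partial y_n}=1,$$
using $\chi(0)=0$ on the bottom and (3.1) on the side. Since $\hat A$ is compact, $\Psi$ is a diffeomorphism from a neighborhood of $\hat A$ onto a neighborhood $N$ of $A$.

Let $\mathcal G$ be the image of the foliation $\{x=\text{const}\}$. Its leaves are graphs of exact 1–forms in $y$, so they are Lagrangian and (a) holds. The formula for $\Psi(te_1,y)$ gives (b).

For (c), we have
$$\Psi^*\omega_0=d\Big(\sum \frac{\partial H}{\partial y_i}\,dy_i\Big)=-d\Big(\sum\frac{\partial H}{\partial x_i}\,dx_i\Big)=\sum dx_i\wedge d\Big(\frac{\partial H}{\partial x_i}\Big).$$
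So $\partial_xH$ gives affine coordinates on the plaques. At $x=e_1$ these are
$$P(y)=y+\psi(y)\,e_n ,$$
and $\det dP=1+\partial\psi/\partial y_n$. By (3.1), this equals $1$ near $\partial D$, while $\int_D\det dP=\operatorname{vol}(D)-\int b<0$. ∎

## 4 Extending sweeps

In a foliation chart with coordinates $(x,z)$ and plaques $\{x=\text{const}\}$, the bundle $(T\mathcal F)^\perp$ has the form $dz=B(x,z)\,dx$ for a smooth matrix function $B$. A sweep is therefore locally given by a path $x=\xi(t)$, the same for all nearby tracks, together with solutions of
$$z'=B(\xi(t),z)\,\xi'(t). \tag{4.1}$$
We say that these tracks *lie over* $\xi$. We will use the standard fact that a locally compatible family of germs along a compact subset of a manifold comes from a single map defined on a neighborhood of that subset.

**Lemma 12.** *Let $W$ be a connected manifold and let $f_0\colon W\to X$ be smooth and tangent to $\mathcal F$.*

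1. *Two sweeps of $W$ over $[0,T]$ which start at $f_0$ and have the same track at one point are equal.*
2. *If $f_0$ is an immersion, then so is every $f_t$ in a sweep starting at $f_0$.*
3. *Every smooth path $c\colon[0,T]\to X$ orthogonal to $\mathcal F$, with $c(0)=f_0(w)$, is the track of $w$ in a sweep of some neighborhood of $w$ starting at $f_0$.*
4. *Let $K\subset W$ be compact and $w\in K$. Let $\xi$ be the germ of a smooth path of plaques, starting at the plaque through $f_0(w)$. Suppose the holonomy along the image of every loop in $W$ based at $w$ fixes $\xi$. Then, for some $\epsilon>0$, $f_0$ extends to a sweep over $[0,\epsilon]$ of a neighborhood of $K$ in which the track of $w$ lies over $\xi$.*

*Proof.* Cover a track, or the path $c$, by finitely many charts. In each chart this one path determines $\xi$. Nearby tracks are then determined by (4.1) and their initial values, and they exist for the same time. This gives (3). It also shows that the set of points at which two sweeps have the same track is open; this set is also closed, which gives (1). The flow of (4.1) consists of local diffeomorphisms between plaques, which gives (2).

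For (4), holonomy carries $\xi$ to a germ of a path of plaques at $f_0(w')$ for every $w'\in W$. By hypothesis the result does not depend on the path from $w$ to $w'$. Solving (4.1) over these germs gives locally compatible germs of sweeps along $K\times\{0\}$, and these come from a single sweep. ∎

*Proof of Proposition 8.* Fix $s_0\in S$. Let $E$ be the set of $T\in[0,1]$ for which $f_0$ extends to a sweep over $[0,T]$ of some neighborhood of $K$, with $\gamma(s_0,\cdot)$ as the track of $\sigma(s_0)$. We may always shrink the neighborhood to be connected and simply connected.

By Lemma 12, each such sweep consists of immersions and satisfies $f_t\circ\sigma=\gamma_t$. Moreover any two of them agree near $K$ on their common time interval. The set $E$ is an interval containing $0$, and we must show that it contains $1$.

First, $E$ is open in $[0,1]$. If $T\in E$ and $T<1$, apply Lemma 12(4) to $f_T$ and to the path of plaques under $\gamma(s_0,\cdot)$. The holonomy condition holds because the neighborhood is simply connected. The old and new sweeps join smoothly, since on both sides of $T$ they solve (4.1) over holonomy images of the same smooth path.

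Now suppose that $0<T\le 1$ and $[0,T)\subset E$. We show that $T\in E$ in three steps.

*The tracks through $K$ have bounded speed.* Fix a metric on $S$, and put
$$V=\max|\partial_t\gamma|,\qquad \ell=\operatorname{diam}(S)\cdot\max|d\gamma_t|,$$
where both maxima are taken over $S\times[0,1]$. Let $t<T$. By Lemma 9, the form $\theta_t$ is parallel on a simply connected neighborhood of $K$. So $\theta_t=du_t$ for some function $u_t$, and $|du_t|=|\partial_tf|$.

On $\sigma(S)$ we have $|du_t|\le V$. Since $S$ is connected, integrating along paths in $S$ shows that $u_t$ varies by at most $V\ell$ on $\sigma(S)$. As $\partial K\subset\sigma(S)$, Lemma 10 gives
$$|\partial_tf|\le e^\Lambda V\max\{1,\ell\}\qquad\text{on } K\times[0,T).$$
(If $u_t$ is constant, this bound is trivial.) Since $g$ is complete, the maps $f_t|K$ converge uniformly as $t\to T$. So $f$ extends continuously to $K\times[0,T]$.

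*These tracks are smooth up to time $T$.* Given $k\in K$, choose a connected neighborhood $K'$ of $k$ in $K$, and $\epsilon>0$, so that $f(K'\times[T-\epsilon,T])$ lies in one foliation chart. For $t<T$, the function $x\circ f_t$ is locally constant on $K'$, hence constant. So all the tracks through $K'$ lie over one continuous path $\xi$ on $[T-\epsilon,T]$.

Each of these tracks solves (4.1) for $t<T$ and converges in the chart as $t\to T$. It is therefore smooth up to $T$ if and only if $\xi$ is. Thus smoothness up to $T$ is a locally constant property on $K$. It holds at $\sigma(s_0)$, and $K$ is connected, so it holds everywhere on $K$.

*These tracks belong to one sweep over $[0,T]$.* By Lemma 12(3), the track of each $k\in K$ belongs to a sweep $f^k$ over $[0,T]$ of a neighborhood $W_k$ of $k$, starting at $f_0$. Choose a connected neighborhood $K'$ of $k$ in $K$ with $K'\subset W_k$.

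For each $t<T$, Lemma 12(1) shows that $f^k$ agrees with our sweep over $[0,t]$ on the component of their common domain which contains $k$. This component contains $K'$. Letting $t\to T$, we see that $f^k$ and $f^{k'}$ have the same track at $k'$ for every $k'\in K'$. By Lemma 12(1) again, they agree near $k'$. The germs $f^k$ are thus locally compatible along $K$, and they define a sweep over $[0,T]$ of a neighborhood of $K$.

Hence $T\in E$, and so $E=[0,1]$. ∎

## 5 Filling in plane loops

It remains to supply the plane topology used in the proof of Theorem 3.

**Lemma 13.** *Let $\Sigma\subset\mathbb R^2$ be the image of a loop, and let $K$ be the complement of the unbounded component of $\mathbb R^2-\Sigma$. Then $\partial K\subset\Sigma\subset K$, and $K$ is solid.*

*Proof.* The set $K$ is compact, and $K-\Sigma$ is open because it is a union of components of $\mathbb R^2-\Sigma$. This gives the two inclusions. A straight segment starting in $K$ stays in $K$ until it first meets $\Sigma$. Since $\Sigma$ is connected, so is $K$.

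Points of $K-\Sigma$ are interior to $K$, so they have small connected neighborhoods. Let $k\in\Sigma$. A continuous image of a circle in the plane is locally connected [9], so $k$ has an arbitrarily small connected neighborhood $C$ in $\Sigma$. Choose a small round disk $B$ centered at $k$ with $B\cap\Sigma\subset C$. The segment from any point of $K\cap B$ towards $k$ stays in $K\cap B$ until it meets $C$. So $C\cup(K\cap B)$ is a small connected neighborhood of $k$ in $K$.

Finally, let $O$ be an open set containing $K$. Choose a compact smooth surface $Y\subset O$ with $K$ in its interior. In $S^2=\mathbb R^2\cup\{\infty\}$, the set $S^2-\operatorname{int}Y$ has finitely many components. Since $S^2-K$ is open and connected, we can join them by finitely many arcs which miss $K$. This gives a closed connected set $Z$ disjoint from $K$. Every component of the complement of a closed connected subset of $S^2$ is simply connected. The component of $S^2-Z$ containing $K$ lies in $O$, and is the required neighborhood. ∎
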